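\documentclass[11pt]{article}
\usepackage{fullpage,amsfonts,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\def\c{{\mathcal C}}
\def\K{{\mathcal K}}
\def\SS{{\mathcal S}}
\def\T{{\mathcal T}}
\def\H{{\mathbb H}}
\def\L{{\mathbb L}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\s{{\mathfrak s}}
\def\uu{{\mathfrak u}}
\def\del{{\partial}}
\def\gr{{\rm gr}}
\def\Hom{{\rm Hom}}
\def\Cone{{\rm Cone}}
\def\Spinc{{\rm Spin}^c}

\begin{document}

\title{Lattice cohomology and Floer homology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove N\'emethi's conjecture with integer coefficients: the lattice cohomology of a negative definite plumbed 3-manifold is isomorphic to its Heegaard Floer homology, as an absolutely graded $\Z[U]$-module. Zemke proved this over $\Z/2\Z$. Our isomorphism identifies Greene's surgery triangle for lattice cohomology with the one for $HF^+$. We also show that every finite abelian group occurs as a summand of these invariants.
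\end{abstract}

\section{Introduction.}

This paper compares two invariants of a negative definite plumbed manifold: the Heegaard Floer homology $HF^+$ and the lattice cohomology $\H^+$. Both are defined over the integers, and we show that they agree over the integers.

We first fix the class of manifolds. Let $G$ be a finite forest with vertex set $V$ and integer weights $m(v)$. Plumbing disk bundles over $S^2$ according to $G$ produces a 4-manifold $X(G)$ with boundary $Y(G)$; for disconnected $G$ we take boundary connected sums. The group $L=H_2(X(G))$ has a basis $\{E_v\}$ with $E_v^2=m(v)$. For $v\ne w$, the product $E_v\cdot E_w$ is $1$ if $v$ and $w$ are adjacent and $0$ otherwise.

\begin{defin}
The forest $G$ is {\em negative definite} if this pairing is.
\end{defin}

\noindent The negative definite trees give the rational homology spheres that arise as links of normal surface singularities.

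Ozsv\'ath and Szab\'o computed $HF^+(-Y(G))$ when $G$ has at most one bad vertex \cite{OSplumbed}. N\'emethi extended the computation to almost rational graphs \cite{Nplumbed}. He then defined $\H^+(G)$ and conjectured that it gives the answer for every negative definite tree \cite[Conjecture 5.2.4]{Nlattice}. Greene proved a surgery triangle for $\H^+$ over $\Z/2\Z$ \cite{Greene}, with the aim of matching it with the Floer triangle, and N\'emethi lifted the triangle to $\Z$ \cite{Nexact}. Working over $\Z/2\Z$, Ozsv\'ath, Stipsicz and Szab\'o constructed a spectral sequence from one theory to the other \cite{OSS}. Finally, Zemke proved that the two are isomorphic over $\Z/2\Z$, for all plumbing trees \cite{Zlattice}; see \cite{Khan} for the correction terms. These last results rest on the link surgery formula, which is a mod $2$ theorem.

Our main result, Theorem \ref{thm:main}, proves the conjecture over $\Z$, at the chain level and with absolute gradings. The equivalence respects the maps in the surgery triangle, so Greene's triangle is not only analogous to the Floer triangle but isomorphic to it (Corollary \ref{cor:triangle}). The coefficients matter: Theorem \ref{thm:torsion} shows that the lattice cohomology, and hence the Floer homology of a singularity link, can contain any finite abelian group. Torsion in the Floer homology of homology spheres was found very recently by Cheng, Li and Wang \cite{CLW}, who embed simplicial chain complexes in grid complexes. We also start from a simplicial complex, but the construction is different. We do not treat indefinite graphs, for which the integral comparison remains open.

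The proof uses neither the link surgery formula nor Zemke's theorem. It builds $Y(G)$ from the leaves inward, by taking connected sums of knots and passing to the dual knot of a surgery. On the lattice side this procedure goes back to \cite{OSSknots} and \cite{NC}. On the Floer side, the mod $2$ complex of a dual knot was computed by Eftekhary \cite{Ef} and Hedden--Levine \cite{HL}. To iterate, one must also follow the flip map that enters the surgery formula. Mod $2$ this is part of Zemke's theory, and the twisted complex of \S\ref{s:dual} is modeled on the one in \cite{Zgeneral}. Our new step is to work in the universal cover of the symmetric product. There the auxiliary Floer homology groups have rank one, so the gradings determine the maps up to sign, and the only new polygon we have to count is a small triangle.

\section{The lattice complex.}\label{s:lattice}

A {\em graded complex} is a free complex over $\Z[U]$, with $\deg U=-2$, whose gradings lie in a coset of $\Z$ in $\Q$ and which has finitely many basis elements above any given degree. It is convenient to set $U=1$ and remember the function $\gr$ on the basis. A map then has degree $d$ if it takes each basis element $x$ to a combination of basis elements $y$ with $\gr(y)\in\gr(x)+d+2\N$, where $0\in\N$.

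A {\em bigraded complex} $C$ carries two such functions $\gr_0,\gr_1$, whose difference lies in one coset of $2\Z$, and its differential has degree $-1$ for both. Equivalently, it is a free complex over $\Z[U_0,U_1]$. We write $C^i$ for $C$ graded by $\gr_i$ alone. If $\gr_0\equiv\gr_1+a \pmod 2$, we write $C[a]$ for $C$ graded by $\max(\gr_0,\gr_1+a)$. These operations preserve homotopy equivalences. The ground rings have finite global dimension, so a quasi-isomorphism of (bi)graded complexes is a homotopy equivalence.

Let $G$ be negative definite. A spin$^c$ structure $\s$ on $Y(G)$ is a coset of $2L$ in the set of characteristic vectors $k\in\Hom(L,\Z)$. For $k\in\s$ and $S\subset V$, let $(k,S)$ be the cube with vertices $k+2\sum_{w\in S'}E_w$, $S'\subset S$. Put $h(k)=(k^2+|V|)/4$.

\begin{defin}
The {\em lattice complex} $\L(G,\s)$ is the cellular chain complex of these cubes, graded by
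\[ \gr(k,S)=|S|+\min\{h(k')\mid k'\text{ is a vertex of }(k,S)\}. \]
\end{defin}

Let $\T^+=\Z[U,U^{-1}]/U\Z[U]$. For a graded complex $C$, let $C^\vee$ be the complex of $\Z[U]$-linear maps $C\to\T^+$ that vanish on almost all basis elements. The complex $\c^+(G)$ of \cite{Greene,Nlattice} is $\bigoplus_\s\L(G,\s)^\vee$, and its homology is $\H^+(G)$. For $r\in h(k)+2\Z$, let $\SS_r=\SS_r(G,\s)$ be the union of the cubes all of whose vertices have $h\ge r$. Then
\[ \H^+(G,\s)=\bigoplus_{q,r}H^q(\SS_r;\Z). \]
The summand $H^q(\SS_r;\Z)$ lies in degree $-r-q$, and $U$ acts by restriction.

We normalize $CF^-$ so that $HF^-(S^3)$ is generated in degree $0$. For a rational homology sphere $Y$ we then have $CF^+(-Y,\s)=CF^-(Y,\s)^\vee$.

\section{Statement of the results.}

Fix $v\in V$, and let $W$ be the 2-handle cobordism from $Y(G-v)$ to $Y(G)$. Each $\uu\in\Spinc(W)$ induces a map $F_\uu$ on $CF^-$, defined up to sign and homotopy, of degree
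\[ \delta(\uu)=(c_1(\uu)^2+1)/4. \]
A characteristic vector $k$ for $G-v$ that agrees with $\uu$ on $Y(G-v)$ glues with it to a characteristic vector $k\cup\uu$ for $G$, and every characteristic vector for $G$ arises exactly once in this way. The rule $\iota_\uu(k,S)=(k\cup\uu,S)$ defines a chain map of degree $\delta(\uu)$. The map $B:\c^+(G)\to\c^+(G-v)$ in Greene's triangle is $\sum_\uu\iota_\uu^\vee$.

\begin{thm}\label{thm:main}
For every negative definite forest $G$ and every $\s\in\Spinc(Y(G))$, there is a degree-preserving homotopy equivalence of complexes over $\Z[U]$,
\[ \Psi_G:\L(G,\s)\to CF^-(Y(G),\s;\Z). \]
Hence $\H^+(G,\s)\cong HF^+(-Y(G),\s;\Z)$ as absolutely graded $\Z[U]$-modules. Given $v\in V$, the equivalences for $G$ and $G-v$ can be chosen so that $\Psi_G\circ\iota_\uu\simeq\pm F_\uu\circ\Psi_{G-v}$ for all $\uu\in\Spinc(W)$.
\end{thm}

Let $G_{+1}(v)$ be the result of adding one to $m(v)$. It need not be negative definite.

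\begin{cor}\label{cor:triangle}
Let $G$ be negative definite. The integral Floer triangle
\[ \cdots\to HF^+(-Y(G_{+1}(v)))\to HF^+(-Y(G))\to HF^+(-Y(G-v))\to\cdots \]
is isomorphic to the long exact sequence of
\[ 0\to\ker B'\to\c^+(G)\stackrel{B'}{\longrightarrow}\c^+(G-v)\to0, \]
where $B'=\sum\pm\iota_\uu^\vee$ for suitable signs. Over $\Z/2\Z$, the Floer triangle is isomorphic to the triangle of \cite[Theorem 3.1]{Greene}.
\end{cor}

\begin{proof}
The Floer triangle is the long exact sequence of the mapping cone of a chain map $\sum\pm F_\uu^\vee$ \cite[\S6]{OSrational}, \cite[\S6]{AM}. Dualize the homotopies of Theorem \ref{thm:main} and add them with these signs. The sum is finite on each element, since $\delta(\uu)\to-\infty$. This identifies the cone with that of $B'$, and $B'$ is surjective because each $\iota_\uu$ is an inclusion of basis elements. Mod $2$ we have $B'=B$, whose kernel is $\c^+(G_{+1}(v))$ by Greene's theorem.
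\end{proof}

\noindent We do not compare the signs in $B'$ with those chosen in \cite{Nexact}.

\begin{thm}\label{thm:torsion}
Every finite abelian group is a direct summand of $H^4(\SS_r(G,\s);\Z)$ for some negative definite tree $G$ and some $\s,r$. It is therefore a direct summand of $HF^+(-Y(G);\Z)$.
\end{thm}

In \S\ref{s:induction} we reduce Theorem \ref{thm:main} to two statements about knots, which we prove in \S\S\ref{s:cover}--\ref{s:dual}. Theorem \ref{thm:torsion} is proved in \S\ref{s:torsion}.

\section{Definition of the objects appearing in the induction.}\label{s:induction}

\subsection{Systems.}

Let $Y$ be a rational homology sphere and $\kappa\in H^2(Y)$. A {\em system} over $(Y,\kappa)$ consists of a bigraded complex $C_\s$ for each $\s\in\Spinc(Y)$, together with degree $0$ homotopy equivalences
\[ f:C_\s^0\to C^1_{\s-\kappa}, \]
called {\em flips}. A {\em morphism} of systems is a family of chain maps of bidegree $(0,0)$ that commute with the flips up to homotopy and up to a sign depending on $\s$. It is an {\em equivalence} if each of these maps is a homotopy equivalence. The tensor product of systems over $(Y_1,\kappa_1)$ and $(Y_2,\kappa_2)$ is a system over $(Y_1\#Y_2,\kappa_1+\kappa_2)$.

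Let $W$ be a negative definite cobordism from $Y$ to a rational homology sphere $Y'$, given by one 2-handle attached along an oriented knot $K$ dual to $\kappa$. Let $K'\subset Y'$ be the boundary of the cocore, with either orientation, and let $\kappa'$ be its dual. The classes $e,e'\in H^2(W)$ dual to the core and the cocore restrict to $(\kappa,0)$ and $(0,\kappa')$ on $(Y,Y')$. Define $\delta(\uu)$ as before. Since $e\cdot e'=\pm1$,
\begin{equation}\label{eqn:mixed}
\delta(\uu+e+e')-\delta(\uu+e)-\delta(\uu+e')+\delta(\uu)=\pm2.
\end{equation}

Given a system $C$ over $(Y,\kappa)$, we define a system $\Phi C$ over $(Y',\kappa')$ by
\begin{equation}\label{eqn:cone}
(\Phi C)_{\s'}=\Cone\Big(\bigoplus_\uu C^0_{\uu|Y}\longrightarrow\bigoplus_\uu C_{\uu|Y}\Big).
\end{equation}
Here $\uu$ runs over the spin$^c$ structures on $W$ that restrict to $\s'$, which form a free orbit under translation by $e$. The map sends $y$ in the summand $\uu$ to $y$ in the summand $\uu$, minus $f(y)$ in the summand $\uu-e$. For $j=0,1$, the $j$th grading on the first and second sums is, respectively,
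\[ \gr_0+\delta(\uu+je')+1\qquad\text{and}\qquad\max_{i=0,1}\big(\gr_i+\delta(\uu+ie+je')\big). \]
We require the two terms in the maximum to agree mod $2$; this will hold in all our examples. The flips of $\Phi C$ are the reindexings $\uu\mapsto\uu-e'$.

An equivalence $C\to\tilde C$ induces an equivalence $\Phi C\to\Phi\tilde C$. Indeed, apply the given maps to the summands, use the given homotopies as off-diagonal terms, and adjust the signs one at a time along each orbit. These signs are determined up to one overall sign for each $\s'$, so the resulting maps commute with reindexing up to sign.

\subsection{The system of a knot.}\label{ss:knot}

Let $(\Sigma,\alpha,\bar\beta,z_0,z_1)$ be a diagram of an oriented knot $K\subset Y$, labeled so that $\s_{z_1}-\s_{z_0}=\kappa$ is dual to $K$. Let $\K(K)_\s$ be the integral knot Floer complex on the generators with $\s_{z_0}=\s$, bigraded by the absolute gradings for $z_0$ and $z_1$. Choose a disk $D\subset\Sigma-\alpha$ containing both basepoints, and an attaching set $\beta$ that misses $D$ and bounds the same handlebody as $\bar\beta$. The flip is defined by the Heegaard moves
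\[ CF^-(\alpha,\bar\beta,z_0)\stackrel{\simeq}{\longleftarrow}CF^-(\alpha,\beta,z_0)=CF^-(\alpha,\beta,z_1)\stackrel{\simeq}{\longrightarrow}CF^-(\alpha,\bar\beta,z_1). \]
This is the usual flip, which moves the basepoint along the half of $K$ in the $\alpha$-handlebody. By Gartner's theorem \cite{Gartner}, the maps on $CF^-(\,\cdot\,;\Z)$ induced by Heegaard moves are natural up to sign and homotopy. So doubly pointed Heegaard moves commute with the flips, and the system $\K(K)$ is an invariant of $(Y,K)$ up to equivalence.

\begin{prop}\label{prop:sum}
The systems $\K(K_1\#K_2)$ and $\K(K_1)\otimes\K(K_2)$ are equivalent.
\end{prop}

\begin{prop}\label{prop:dual}
For $W$, $K$ and $K'$ as above, there is an equivalence $\phi:\Phi\K(K)\to\K(K')$. On the summand $\uu$ of the second sum in (\ref{eqn:cone}), regarded as a map from $\K(K)^0$ to $\K(K')^0$, it is $\pm F_\uu$.
\end{prop}

\subsection{The system of a graph.}

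Let $R\subset V$ contain at most one vertex from each component of $G$. Define $\ell\in\Hom(L,\Z)$ by $\ell(E_w)=1$ for $w\in R$ and $\ell(E_w)=0$ otherwise. The system $\L(G,R)$ consists of the complexes $\L(G,\s)$ with
\[ \gr_j(k,S)=\gr(k+2j\ell,S),\qquad f(k,S)=(k-2\ell,S). \]
Let $K_R\subset Y(G)$ be the connected sum of the meridians of the vertices in $R$, or an unknot if $R$ is empty. It is dual to $\ell|Y(G)$. If $R'$ is the set of neighbors of $v$, then the handle of $v$ is attached along $K_{R'}\subset Y(G-v)$, and its dual knot is $K_{\{v\}}$. The following lemma is a chain-level form of the surgery formulas in \cite{OSSknots,NC}.

\begin{lem}\label{lem:lattice}
There is an equivalence $\L(G,\{v\})\to\Phi\L(G-v,R')$ that takes $(k\cup\uu,S)$, for $v\notin S$, to $(k,S)$ in the summand $\uu$ of the second sum.
\end{lem}

\begin{proof}
Let $\ell'$ be the functional of $R'$. Adding $2E_v$ to $k\cup\uu$ gives $(k+2\ell')\cup(\uu+e)$, and adding $2\ell$ gives $k\cup(\uu+e')$. For a cube $\sigma$ not involving $v$, put $\sigma_t=\sigma+2tE_v$, and let $\pi_t$ be the prism between $\sigma_{t-1}$ and $\sigma_t$. Match the cubes $\sigma_t$ with the second sum in (\ref{eqn:cone}), and the prisms $\pi_t$ with the corresponding elements of the first sum. This identifies the two complexes and their flips, apart from the gradings. With $w_j(t)=\gr_j(\sigma_t)$, the gradings are
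\[
\begin{array}{c|cc}
 &\sigma_t&\pi_t\\ \hline
\L(G,\{v\})&w_j(t)&1+\min(w_j(t-1),w_j(t))\\
\Phi\L(G-v,R')&\max(w_j(t),w_j(t+1))&1+w_j(t).
\end{array}
\]
So the identity has bidegree $(0,0)$. To see that it is a quasi-isomorphism, filter by $\dim\sigma$. Fix $\sigma$ and numbers $d_j\equiv w_j\pmod 2$, and let
\[ J=\{t\mid w_0(t)\ge d_0,\ w_1(t)\ge d_1\}. \]
The corresponding part of the source consists of the $\sigma_t$ with $t\in J$ and the prisms between them. That of the target consists of the $\pi_t$ with $t\in J$ and their ends. It contains no other $\sigma_t$: otherwise one of $t,t+1$ would satisfy only the first inequality and the other only the second, so $w_1-w_0$ would jump by at least $4$, contrary to (\ref{eqn:mixed}). Each side is thus a union of intervals, one for each run of consecutive integers in $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Propositions \ref{prop:sum} and \ref{prop:dual}]
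We show by induction on $|V|$ that $\L(G,R)$ is equivalent to $\K(K_R)$. The empty graph corresponds to the unknot in $S^3$. If $R=\{v\}$, we compose
\[ \L(G,\{v\})\to\Phi\L(G-v,R')\to\Phi\K(K_{R'})\stackrel{\phi}{\longrightarrow}\K(K_{\{v\}}). \]
Forgetting $\gr_1$ gives $\Psi_G$. The relation with $\iota_\uu$ follows from Lemma \ref{lem:lattice} and the last sentence of Proposition \ref{prop:dual}. If $R$ is empty, both systems have $\gr_0=\gr_1$ and identity flips, so $\Psi_G$ is the required equivalence. If $|R|\ge2$, then $G$ is disconnected and $\L(G,R)$ is the tensor product of the systems of its components, so Proposition \ref{prop:sum} applies.
\end{proof}

\section{Floer complexes in the universal cover.}\label{s:cover}

Consider finitely many attaching sets and basepoints on a surface $\Sigma$ of genus $g\ge3$. We assume that the diagram is weakly admissible for each basepoint. This can be arranged by winding away from a disk containing the basepoints, while leaving fixed any subcollection that is already admissible \cite[\S\S5, 8]{OSdisks}. Signed counts of holomorphic polygons in ${\rm Sym}^g(\Sigma)$ satisfy the $A_\infty$ relations; see \cite[\S8]{OSdisks}, \cite{AM} and \cite[\S12]{Seidel} for the orientations.

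The universal cover of ${\rm Sym}^g(\Sigma)$ has deck group $H_1(\Sigma)$. A {\em sheet} is a component of the preimage of a Heegaard torus, and is a copy of $\R^g$. Since sheets are contractible, any two coherent choices of orientations differ in the cover only by the signs of intersection points. We may therefore pass between the conventions of the cited papers.

Two sheets $P,Q$ and a basepoint $z$ determine a spin$^c$ structure $\s_z(P,Q)$ on the 3-manifold $Y_{PQ}$ presented by their attaching sets. The deck transformations preserving both sheets form a copy of $H^1(Y_{PQ})$. In the cover, $c_1$ is dual to the divisor of $z$, so we may grade the sheets in the complement of this divisor. This gives functions $\gr_z$ on the sets $P\cap Q$, well defined up to a choice of one constant for each sheet, such that a polygon $\psi$ with inputs $x_1,\dots,x_n$ and output $y$ satisfies
\begin{equation}\label{eqn:index}
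\gr_z(y)=\gr_z(x_1)+\dots+\gr_z(x_n)-\mu(\psi)+2n_z(\psi).
\end{equation}

Suppose that $\s_z(P,Q)$ is torsion, so that $\gr_z$ takes finitely many values on $P\cap Q$. Let $C^z(P,Q)$ consist, in degree $d$, of all {\em possibly infinite} sums of points of $P\cap Q$ with $\gr_z\in d+2\N$. If $Y_{PQ}$ is a rational homology sphere, this is $CF^-$. In general it is $CF^-$ with twisted coefficients in the module of all functions $H^1(Y_{PQ})\to\Z$. Imposing the condition at two basepoints gives a complex $C^{z,z'}(P,Q)$ over $\Z[U_0,U_1]$.

Counting polygons with $\mu=2-n$ defines operations $m_n$. These are defined whenever all the inputs have a degree for some common basepoint $z$. Indeed, for a fixed output, (\ref{eqn:index}) bounds $n_z$; admissibility leaves finitely many classes downstairs; and each class has at most one lift with that output. Since $n_z\ge0$, the operation $m_n$ has degree $n-2$ for every such $z$. We write $xy$ for $m_2(x,y)$.

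We need two facts. Call a diagram of $\#^nS^1\times S^2$ {\em standard} if it has $n$ pairs of curves that are small translates meeting twice, $g-n$ pairs meeting once, no other intersections, and all basepoints in the large region.

\begin{enumerate}
\item[(F1)] In a standard diagram, the homology of $C(P,Q)$ is free of rank one. It is generated by a sum, with coefficients $\pm1$, of all lifts in $P\cap Q$ of the top intersection point.

Indeed, modulo the variables the complex is the cubical cochain complex of $\R^n$, up to the signs of the generators. Its $0$-cocycle is a cycle of the full complex for degree reasons. By invariance, the homology is also free of rank one for any pointed diagram of $\#^nS^1\times S^2$, and for any doubly pointed diagram of the unknot in it. We call a cycle that generates the homology a {\em generator}. A generator for two basepoints is a generator for each.

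\item[(F2)] If the attaching sets of $P$ and $Q$ bound the same handlebody, then multiplication by a generator of $C(P,Q)$, on either side, is a quasi-isomorphism. It is the map induced by isotopies and handleslides \cite[\S9]{OSdisks}, \cite[\S8]{OSprop}. With two basepoints, the same holds when the isotopies and handleslides avoid both.
\end{enumerate}

\section{Proof of the connected sum formula.}\label{s:sum}

Take diagrams $(\Sigma_1,\alpha_1,\beta_1,z_0,p)$ and $(\Sigma_2,\alpha_2,\beta_2,p,z_1)$ of $K_1$ and $K_2$, of genus at least $3$. Choose them so that the two basepoints of each are joined by an arc that misses $\alpha_i$ and meets $\beta_i$ once. Form the connected sum at $p$, and let $D$ be a neighborhood of the union of the arcs. Choose attaching sets $\gamma_i\subset\Sigma_i$ missing $D$ such that $(\gamma_1,\beta_1)$ and $(\gamma_2,\alpha_2)$ are standard diagrams of $S^3$. Consider
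\[ P_1=\alpha_1\alpha_2,\quad P_2=\beta_1\alpha_2,\quad P_3=\beta_1\beta_2,\quad P'=\alpha_1\gamma_2,\quad P''=\gamma_1\alpha_2, \]
where repeated curves are replaced by small translates. With the basepoints $z_0,z_1$, the pairs $(P_1,P_3)$, $(P',P_2)$ and $(P'',P_3)$ present $K_1\#K_2$, $K_1$ and $K_2$. The pairs $(P_1,P_2)$ and $(P_2,P_3)$ present $K_1$ and $K_2$, with copies of $S^1\times S^2$ added to the ambient manifold. The pairs $(P',P_1)$ and $(P'',P_2)$ present unknots in sums of copies of $S^1\times S^2$.

To each of these pairs we attach a system $\K(\cdot,\cdot)$, using the complexes $C^{z_0,z_1}$ for sheets with torsion spin$^c$ structure. To define the flips, replace each attaching set that meets $D$ by one that bounds the same handlebody and misses $D$, and pass between the two by (F2), at $z_0$ and at $z_1$. For the first three pairs this is the construction of \S\ref{ss:knot}. The other complexes are flat but not free, so we work in derived categories, and for the moment with relative gradings.

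These systems do not depend on the choice of sheets, because a deck transformation preserving both sheets acts as $\pm1$. For the unknots this is (F1). For $(P_1,P_2)$ and $(P_2,P_3)$, stretch the neck and use the 1-handle chain map $x\mapsto x\times\Theta$, where $\Theta$ is the top intersection point of the parallel curves \cite[\S4.3]{OStri}. Summing over lifts gives a chain map from the complex of $K_i$ that is invariant, up to sign, under the deck transformations in question. By (F1) it is a quasi-isomorphism modulo the variables, and hence a quasi-isomorphism.

By associativity, multiplication commutes with the flips up to sign. So we have morphisms
\begin{align*}
\K(P_1,P_2)\otimes\K(P_2,P_3)&\to\K(P_1,P_3),\\
\K(P',P_1)\otimes\K(P_1,P_2)&\to\K(P',P_2),\\
\K(P'',P_2)\otimes\K(P_2,P_3)&\to\K(P'',P_3).
\end{align*}
Each is a quasi-isomorphism, by the argument of Ozsv\'ath and Szab\'o for the K\"unneth formula \cite[\S6]{OSprop}, \cite[\S5]{OSrational}, which we recall. The gradings are bounded above, so we may set $U_0=U_1=0$. We may then filter by $\gr_p$, which takes finitely many values. The associated graded map counts only polygons that miss $z_0$, $p$ and $z_1$. For a split almost complex structure it is the tensor product of the corresponding maps for $\Sigma_1$ and $\Sigma_2$. On each $\Sigma_i$, two consecutive sets of the triple are translates of each other, so that map is a quasi-isomorphism by (F1) and (F2).

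By (F1), the systems $\K(P',P_1)$ and $\K(P'',P_2)$ have rank one, and their flips are $\pm1$. The last two morphisms therefore identify $\K(P_1,P_2)$ with $\K(K_1)$ and $\K(P_2,P_3)$ with $\K(K_2)$. The first now gives the desired equivalence, up to a shift in the gradings of each complex. These shifts vanish, because the K\"unneth formula for $CF^-$ respects absolute gradings \cite[\S4]{OSabs}, and a non-zero module that is bounded above is not isomorphic to a shift of itself. This proves Proposition \ref{prop:sum}.

\section{Proof of the dual knot formula.}\label{s:dual}

\subsection{The diagram.}\label{ss:diagram}

Let $(\Sigma,\alpha,\beta_0)$ be a diagram of the exterior of $K$, where $\beta_0$ has $g-1$ curves. Represent the meridian and the framing by curves $c,b\subset\Sigma-\beta_0$ that meet once. In a small disk $D$ about this crossing, place basepoints $z_{ij}$ in the four quadrants, so that $i\in\{0,1\}$ records the side of $c$ and $j\in\{0,1\}$ the side of $b$.

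Let $\bar\gamma=c\cup\beta_0$ and $\bar\beta=b\cup\beta_0$, and let $\bar\beta'$ be a small translate of $\bar\beta$. Perturb the copies of $\beta_0$ so that these three sets are pairwise standard. Let $\gamma$ and $\beta$ be isotopic copies of $\bar\gamma$ and $\bar\beta$ that miss $D$. We obtain admissibility by winding only $\alpha$, $\gamma$ and $\beta$. Then $(\alpha,\bar\gamma,z_{0j},z_{1j})$ presents $K$, and $(\alpha,\bar\beta,z_{i0},z_{i1})$ presents $K'$.

Fix a sheet $A$ over $\alpha$, and normalize all gradings so that those on $C(A,\cdot)$ are the absolute ones. On a pair of sheets neither of which lies over $\bar\gamma$, the grading $\gr_{z_{ij}}$ is then independent of $i$. If neither lies over $\bar\beta$ or $\bar\beta'$, it is independent of $j$. The deck transformations preserving $A$ act freely on the other sheets, and we make all our choices invariantly under them.

Given $\s'$, choose a sheet $\bar Q$ over $\bar\beta$ with $\s_{z_{00}}(A,\bar Q)=\s'$, and let $\bar Q'$ be the nearby sheet over $\bar\beta'$. For $j=0,1$, let $Q^j$ be the sheet over $\beta$ for which $\s_{z_{0j}}(Q^j,\bar Q)$ is torsion. The sheets over $\bar\gamma$ that meet $\bar Q$ form a sequence $\bar P_t$, $t\in\Z$, of successive translates by the class of $b$. We index them so that there are sheets $P_t$ over $\gamma$ with $\s_{z_{i0}}(P_t,\bar P_{t-i})$ torsion for $i=0,1$. Choose generators
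\[ \theta^i_t\in C^{z_{i0},z_{i1}}(P_t,\bar P_{t-i}),\qquad\eta^j\in C^{z_{0j},z_{1j}}(Q^j,\bar Q). \]
They have degree $0$, and they define the flips of $\K(K)$ and $\K(K')$.

A triangle on $(A,\bar P_t,\bar Q)$ and a basepoint determine a spin$^c$ structure on $W$. Moving the basepoint across $c$ or $b$ changes it by the dual of the core or the cocore, respectively \cite[\S3]{Zgradings}, while multiplying by $\theta$ or $\eta$ does not change it. So at $z_{ij}$ it equals $\uu+(t+i)e+je'$, for a fixed $\uu$ restricting to $\s'$. Write $\delta(t,s)=\delta(\uu+te+se')$. The generators given by (F1) have the following degrees at $z_{ij}$:
\[
\begin{array}{c|c|c|c}
C(\bar P_t,\bar Q)&C(P_t,\bar Q)&C(\bar Q',\bar P_t)&C(\bar Q',P_t)\\ \hline
\delta(t+i,j)&\delta(t,j)&-1-\delta(t+i,j)&-1-\delta(t,j).
\end{array}
\]
The first two entries are the degree formula for a 2-handle \cite[\S7]{OStri}, and they remain valid with $Q^j$ in place of $\bar Q$. The last two follow by applying (\ref{eqn:index}) to the small triangle of \S\ref{ss:split}, whose output has degree $-1$. Applying (\ref{eqn:index}) at $z_{0j}$ and $z_{1j}$ to a triangle on $(A,\bar P_t,\bar Q)$ also verifies the parity condition in the definition of $\Phi$.

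Let $Z$ be the twisted complex $\Cone(\bigoplus P_t\to\bigoplus\bar P_t)$ with entries $\theta^0_t$ and $-\theta^1_t$; see \cite[\S3]{Seidel} for the sign conventions. Pairing with $A$ gives a complex
\[ Z(A)=\Cone\Big(\bigoplus_tC(A,P_t)\to\bigoplus_tC(A,\bar P_t)\Big), \]
which we grade as in (\ref{eqn:cone}). By (F2), we may use it for $(\Phi\K(K))_{\s'}$.

All degree estimates below follow from one remark. Every polygon we count has at most one side on $\bar\gamma$. The input that precedes this side has a prescribed degree at $z_{ij}$ for one value of $i$: it is either $\theta^i$, or an element graded by a maximum over $i$. Every other input has a prescribed degree for both values of $i$. So we may apply (\ref{eqn:index}) at that $z_{ij}$.

\subsection{$\phi$ is a morphism.}\label{ss:morphism}

For $Q=\bar Q$ or $Q^j$, let $\Hom_j(Z,Q)$ be the following complex. An element of degree $n$ is a family $(x_t,h_t)_{t\in\Z}$, where $x_t\in C(\bar P_t,Q)$ has degree $\delta(t+i,j)+n$ at $z_{ij}$ for both $i$, and $h_t\in C(P_t,Q)$ has degree $\delta(t,j)+n+1$. Up to sign, the differential is
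\[ (x_t,h_t)\mapsto(\del x_t,\ \del h_t+\theta^0_tx_t-\theta^1_tx_{t-1}). \]
By (F1), each factor has homology $\Z[U]$. By (F2), multiplication by $\theta^0_t$ or $\theta^1_t$ is an isomorphism on homology. Hence $\Hom_j(Z,Q)$ has the cohomology of a line with coefficients in $\Z[U]$. That is, its homology is $\Z[U]$, generated by any cycle of degree $0$ in which some $x_t$ is a generator.

For $Q=\bar Q$, let $x_t$ be the standard generator, which serves for all four basepoints. Then $\theta^0_tx_t$ and $\theta^1_tx_{t-1}$ are both generators of $C^{z_{00},z_{01}}(P_t,\bar Q)$, so they are homologous up to sign. Choosing the signs of the $x_t$ successively, we find $h_t$ such that $\phi=(x_t,h_t)$ is a cycle of degree $0$ in $\Hom_j(Z,\bar Q)$ for both $j$. Multiplication by $\phi$ is a chain map of bidegree $(0,0)$,
\[ \phi:Z(A)\to C(A,\bar Q)=\K(K')_{\s'}. \]
On $C(A,\bar P_t)$ it is multiplication by $x_t$, which at $z_{00}$ is $\pm F_{\uu+te}$.

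Now let $\phi^j$ generate $\Hom_j(Z,Q^j)$. By (F2), $\phi^j\eta^j$ generates $\Hom_j(Z,\bar Q)$, so it is homologous to $\pm\phi$. Thus, for the $j$th grading, the map $\phi$ is homotopic to $\pm\phi^j$ followed by $\eta^j$. The sheet $Q^0$ for $\s'$ serves as the sheet $Q^1$ for $\s'-\kappa'$, with the same $Z$, and the two complexes $\Hom(Z,Q)$ are identified by the reindexing $\uu\mapsto\uu-e'$. It follows that $\phi$ commutes with the flips up to sign and homotopy.

\subsection{$\phi$ has a right inverse.}\label{ss:split}

Choose generators $y_t\in C(\bar Q',P_t)$ and $\bar y_t\in C(\bar Q',\bar P_t)$. The product $y_t\theta_t^i$ is a generator in a standard diagram, so it equals $\pm\bar y_{t-i}$. With suitable signs, $\psi=\sum_ty_t$ is therefore a closed morphism $\bar Q'\to Z$. By the table of degrees, it induces a chain map $C(A,\bar Q')\to Z(A)$ of bidegree $(0,0)$. Only finitely many $t$ contribute to this map, because $\delta(t,j)\to-\infty$ as $|t|\to\infty$. Its composite with $\phi$ is homotopic to multiplication by the cycle $\omega=\psi\phi\in C(\bar Q',\bar Q)$, which has degree $0$. By (F2), it suffices to show that $\omega$ is a generator.

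In degrees $0$ and $-1$, the complex $C(\bar Q',\bar Q)$ consists of the $0$- and $1$-cochains of the cubical decomposition of $\R^g$, up to the signs of the generators. So $\omega$ is a function on $\Z^g$ of constant absolute value $N$, and we must show that $N=1$. Let $\omega_+$ be the contribution of $\sum_{t>0}y_t$. By (\ref{eqn:index}), each polygon contributing to $\omega$ misses one of the basepoints, so it is a lift of one of finitely many classes. Hence $y_t$ contributes only at points whose coordinate in the direction of $b$ is within a fixed distance of $t$. It follows that $|\omega_+|$ is $0$ far to one side and $N$ far to the other.

The differential of $\sum_{t>0}y_t$ is $\pm\bar y_0$, so $\del\omega_+=\pm\bar y_0x_0$. This product has degree $-1$, so the triangles that contribute to it miss the basepoints. They lie in the thin regions of the standard triple $(\bar\beta',\bar\gamma,\bar\beta)$, where there is exactly one candidate. The curve $c$ cuts in two a bigon between $b$ and its translate, and the candidate is the half containing the lower intersection point, together with the small triangle for each curve of $\beta_0$. This union of embedded triangles counts $\pm1$. Its lifts with a side on $\bar P_0$ show that $\del\omega_+$ is $\pm1$ on the edges crossing one hyperplane transverse to $b$, and $0$ on all other edges. Along a line in the direction of $b$, then, $|\omega_+|$ changes exactly once, from $0$ to $1$. Hence $N=1$, and $\phi$ has a right homotopy inverse.

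\subsection{$\phi$ is an equivalence for each grading separately.}\label{ss:closed}

We now use the surgery formula of Ozsv\'ath and Szab\'o \cite[Theorem 6.1]{OSrational}, which is proved over $\Z$. In our notation it reads as follows. Let $C=\K(K)$, and let $A_\uu$ be $C_{\uu|Y}$ graded by $\min(\gr_0+\delta(\uu),\gr_1+\delta(\uu+e))$. Map $A_\uu$ to the copy of $C^0$ indexed by $\uu$ using the identity, and to the copy indexed by $\uu+e$ using the inverse flip. Then there is an isomorphism of $\Z[U]$-modules
\begin{equation}\label{eqn:OS}
HF^+(Y')\cong H_*\Big(\Cone\Big(\bigoplus_{\uu\in\Spinc(W)}A_\uu\to\bigoplus_{\uu\in\Spinc(W)}C^0_{\uu|Y}\Big)\otimes\T^+\Big).
\end{equation}
To compare notations, apply (\ref{eqn:index}) to a triangle. It shows that the two terms in the minimum agree exactly on the generators whose relative spin$^c$ structure is the one, $\xi$, that \cite[Proposition 2.2]{OSrational} assigns to $\uu$. So $A_\uu\otimes\T^+$ is their $A^+_\xi$.

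For any bigraded complex, with the gradings shifted to agree mod $2$, there is an exact sequence
\begin{equation}\label{eqn:MV}
0\to C^{\min}\to C^0\oplus C^1\to C^{\max}\to0.
\end{equation}
Substitute it into (\ref{eqn:cone}) and cancel the first sum against the copies of $C^1$. This shows that the cone in (\ref{eqn:OS}) is homotopy equivalent to $\bigoplus_{\s'}(\Phi C)^0_{\s'}$.

By \S\ref{ss:split}, this last complex is equivalent to $CF^-(Y')\oplus M$, where $M$ is a shift of the cone of $\phi$. Hence
\[ HF^+(Y')\cong HF^+(Y')\oplus H_*(M\otimes\T^+). \]
The kernel of $U$ on $HF^+(Y')$ is a finitely generated group, so $U$ is injective on $H_*(M\otimes\T^+)$. It is also locally nilpotent there, so this module vanishes. Then $M/UM$ is acyclic, and so is $M$, being bounded above. We conclude that $\phi$ is a degree-preserving equivalence
\begin{equation}\label{eqn:closed}
(\Phi\K(K))^0_{\s'}\simeq CF^-(Y',\s').
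\end{equation}
The same holds for the other grading, since $\phi$ commutes with the flips.

\subsection{$\phi$ is an equivalence.}

Fix $\s'$, and fix $a$ such that $\K(K')_{\s'}[a]$ is defined. We claim that for every $d$,
\begin{equation}\label{eqn:claim}
H_d\big(\K(K')_{\s'}[a]\big)\cong H_d\big((\Phi\K(K))_{\s'}[a]\big)
\end{equation}
as abstract groups. We prove this by computing a further surgery in two ways.

Attach 2-handles to $Y\times I$ along $K$ and along a meridian of $K$ with framing $-N$. For large $N$ this gives a negative definite cobordism $W_N$, ending in a manifold $Y''$. Extend $e$ to $W_N$ as the dual of the core of the first handle, and extend $e'$ as the dual of the sphere of square $-N$. Extend $\uu$ to $\uu_N$ so that $c_1(\uu_N)\cdot e'=N+2n$, where $n$ is a fixed integer. Put
\[ \Delta(t,s)=\tfrac14\big(c_1(\uu_N+te+se')^2+2\big)=\Delta(t,0)+2s(n\pm t)-Ns(s-1). \]
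We have $W_N=W\cup W'$, where $W'$ is a handle attached along $K'$. Accordingly $\Delta(t,s)=\delta(t,s)+\delta'(s)$, where $\delta'$ is the degree on $W'$. The difference $\delta'(1)-\delta'(0)$ does not depend on $N$, and we choose $n$ so that it equals $a$. Subtract $\delta'(0)$ from $\Delta$, from $\delta'$ and from the grading of $CF^-(Y'')$. Then $\Delta(t,0)=\delta(t,0)$ and $\Delta(t,1)=\delta(t,1)+a$. For $s\ne0,1$, both $\Delta(t,s)$ and $\delta'(s)$ tend to $-\infty$ with $N$, uniformly in $s$ and $t$. We take $N$ large and consider only degrees at least $d-1$.

First apply (\ref{eqn:closed}) to $W'$. In our range of degrees, only the summands $s=0,1$ of the first sum in (\ref{eqn:cone}) and the summands $s=-1,0,1$ of the second contribute. The summands $s=-1$ and $s=1$ of the second sum are graded by $\gr_1$ and by $\gr_0+a$, and they cancel the first sum. What remains is $\K(K')_{\s'}[a]$. So the left side of (\ref{eqn:claim}) is $HF^-_d(Y'',\uu_N|Y'')$.

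Next attach the handles in the other order. The handle along the meridian adds a lens space summand to $Y$ and turns $K$ into $K\#O$, where $O$ is the core of a Heegaard solid torus. The knot $O$ has a genus one diagram, so each complex in $\K(O)$ has rank one. By (\ref{eqn:closed}) for the unknot, the generator of $CF^-$ of the lens space lies in the largest of the degrees of the extensions of its spin$^c$ structure over the disk bundle. Now apply Proposition \ref{prop:sum}, and apply (\ref{eqn:closed}) to the remaining handle. They compute $CF^-(Y'',\uu_N|Y'')$ as the cone $(\Phi\K(K))^0_{\s'}$, with $\delta(t,0)$ replaced by $\max_s\Delta(t,s)$. In our range of degrees, we may take the maximum over $s=0,1$ only. The cone is then $(\Phi\K(K))_{\s'}[a]$, which proves (\ref{eqn:claim}).

The groups in (\ref{eqn:claim}) are finitely generated, and by \S\ref{ss:split} the map $\phi$ induces a surjection from one to the other. It therefore induces an isomorphism. By \S\ref{ss:closed}, (\ref{eqn:MV}) and the five-lemma, $\phi$ is a quasi-isomorphism for the grading $\min(\gr_0,\gr_1+a)$. The part of degree $d$ for this grading is the part of bidegree $(d,d-a)$ of the bigraded complex. Since $a$ was arbitrary, $\phi$ is a bigraded quasi-isomorphism.

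\medskip

Together with \S\ref{ss:morphism}, this proves Proposition \ref{prop:dual} and completes the proof of Theorem \ref{thm:main}.

\section{Construction of torsion.}\label{s:torsion}

\subsection{Vertex weights can be prescribed.}

Let $H$ be a tree. For each vertex $w$, let $f_w$ be an integer-valued function on a finite interval $I_w\subset\Z$. Set
\[ F(x)=\sum_wf_w(x_w)-\sum_{\text{edges }ww'}x_wx_{w'}, \]
and let $T$ be the union of the cubes in the box $\prod I_w$ on whose vertices $F\le0$.

\begin{lem}\label{lem:realize}
For some negative definite tree $G$ and some $\s,r$, the group $H^*(T)$ is a direct summand of $H^*(\SS_r(G,\s))$.
\end{lem}

\begin{proof}
For any $G$ and $k$, we have $h(k+2x)=h(k)-2\chi(x)$, where
\[ \chi(x)=\sum_w\Big(a_wx_w-m(w)\binom{x_w}{2}\Big)-\sum_{\text{edges }ww'}x_wx_{w'}. \]
The integers $a_w$ can be chosen freely by varying $k$.

Enlarge each $I_w$ by one point at each end, and give $f_w$ such large values there that $F>0$ on the boundary of the enlarged box. Choose $-m(w)$ greater than the valence of $w$ in $H$ and than all second differences of $f_w$. Then $f_w(x)+m(w)\binom x2$ is concave, so it is an affine function plus a finite sum of terms $\min(0,b-x)$ with $b\in\Z$. Let $a_w$ be the slope of the affine function. For each of the other terms, attach to $w$ a leaf with weight $-N$ and linear coefficient $b$. Its coordinate $y$ contributes $(b-x_w)y+N\binom y2$ to $\chi$.

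For large $N$ the resulting tree $G$ is negative definite. Over the enlarged box, the minimum of $\chi$ over the leaf coordinates is $F$ plus a constant, and we choose $r$ to correspond to the level $F=0$. Moreover, $\chi$ exceeds this level whenever some $y\notin\{0,1\}$. So the part $\SS'$ of $\SS_r$ over the original box is a union of components.

On a cube $\sigma$ of the box, no $b-x_w$ takes both signs, so a single choice of the leaf coordinates is optimal at every vertex of $\sigma$. Moving a leaf coordinate to its optimal value does not increase $\chi$. Hence the cubes $\tau$ with $\sigma\times\tau\subset\SS'$ form a contractible complex if $\sigma\subset T$, and there are none otherwise. The projection $\SS'\to T$ is thus a homology isomorphism.
\end{proof}

\subsection{Every finite abelian group occurs.}

Write the given group as $H^2(\Lambda;\Z)$, where $\Lambda$ is a 2-dimensional simplicial complex on $\{1,\dots,n\}$. Adding a vertex if necessary, we may assume that some triple is not a face. Let $\sigma_1,\dots,\sigma_{m-1}$ be the triples that are not faces.

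For $0\le t\le m$, we define weights $w_i(t)\in\{3,4\}$ and a threshold $\vartheta_t$. For $0<t<m$, let $w_i(t)=4$ exactly when $i\in\sigma_t$, and let $\vartheta_t=11$. For $t=0,m$, let $w_i(t)=3$ and $\vartheta_t=3n$. Let $\Lambda_t$ be the family of subsets of $\{1,\dots,n\}$ of total weight at most $\vartheta_t$. Then $\Lambda_0$ and $\Lambda_m$ contain all subsets. Each other $\Lambda_t$ consists of the subsets of size at most $3$, except for $\sigma_t$.

Put $g_i(t)=3^{m-t}w_i(t)$ and $M=4\cdot3^m$. Since $g_i(t)>2g_i(t+1)$, the function $g_i$ is decreasing and convex. Let $H$ be a star, with central coordinate $t\in[0,m]$ and outer coordinates $y_1,\dots,y_n\in[-M,1]$. Define
\[ f_0(t)=\sum_ig_i(t)-3^{m-t}\vartheta_t,\qquad
f_i(y)=\begin{cases}\max_{0\le t\le m}\,(ty-g_i(t)),&y\le-1;\\0,&y=0;\\-M,&y=1.\end{cases} \]
Thus $F=f_0(t)+\sum_i(f_i(y_i)-ty_i)$. On $[-M,0]$, the function $f_i(y)-ty$ is convex with minimum $-g_i(t)$. The point $y=g_i(t+1)-g_i(t)$ is a minimizer for both $t$ and $t+1$.

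Collapse the interval $[-M,0]$ in each coordinate $y_i$ to a point $p_i$. The fibers of each collapse are intervals, so the homology of $T$ is unchanged. The $i$th factor now has three cells: the point $p_i$, of weight $-g_i(t)$; an edge, of weight $0$; and its other endpoint $q_i$, of weight $-M-t\le-g_i(t)$. A product of cells lies in $T$ over $t$ when $f_0(t)$ plus its weights is at most $0$. It lies in $T$ over $[t,t+1]$ when it does so over both endpoints.

Replacing $p_i$ by $q_i$ never increases the weight, so we may change basis from $p_i$ to $p_i-q_i$. The products that involve no $q_i$ then span a direct summand $C$ of the chain complex of $T$. Index such a product by the set $\sigma$ of factors in which it uses the edge. Its total weight over $t$ is
\[ f_0(t)-\sum_{i\notin\sigma}g_i(t)=3^{m-t}\Big(\sum_{i\in\sigma}w_i(t)-\vartheta_t\Big). \]
So $C$ has a generator $\sigma\times\{t\}$ in degree $|\sigma|$ for each $\sigma\in\Lambda_t$, and a generator $\sigma\times[t,t+1]$ in degree $|\sigma|+1$ for each $\sigma\in\Lambda_t\cap\Lambda_{t+1}$. The differential is the product of the simplicial and cellular ones.

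The parts of $C$ over $t=0$ and $t=m$ are acyclic, so we may divide by them. The quotient has top degree $4$, spanned by the $\sigma\times[t,t+1]$ with $|\sigma|=3$, and $H^4(C)$ is the cokernel of the coboundary into this degree. The coboundaries of the generators $\sigma\times\{t\}$ identify the copies of a triple $\sigma$ over consecutive intervals. They kill all the copies of $\sigma$ if $\sigma$ is one of the $\sigma_t$, and otherwise they leave one copy. What remains is the group of 2-cochains on $\Lambda$. The generators with $|\sigma|=2$ impose exactly the simplicial coboundary relations. Hence $H^4(C)\cong H^2(\Lambda;\Z)$.

\medskip

Lemma \ref{lem:realize} now gives the first assertion of Theorem \ref{thm:torsion}, and Theorem \ref{thm:main} gives the second.

\end{document}
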